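\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathcal F}
\newcommand{\wF}{\widetilde{\mathcal F}}
\newcommand{\wM}{\widetilde M}
\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\R}{\mathbf R}
\newcommand{\Sph}{S^2_\infty}
\newcommand{\pin}{\partial_\infty}
\newcommand{\stmt}[1]{\medskip\noindent{\bf #1} $-$ }

\begin{document}

\title{Continuous extension of foliations transverse to\\
pseudo-Anosov or quasigeodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

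\begin{abstract}
Let $\F$ be a Reebless foliation of a closed hyperbolic $3$-manifold. Fenley proved that the lifted leaves extend continuously to the sphere at infinity when $\F$ is almost transverse to a flow which is both pseudo-Anosov and quasigeodesic. We prove that either property of the flow is enough by itself. The main step is to show that a pseudo-Anosov flow in a closed hyperbolic $3$-manifold is quasigeodesic unless it is an $\R$-covered Anosov flow. This was known for flows without singular orbits. It implies that every pseudo-Anosov flow with a singular orbit in such a manifold is quasigeodesic. The proof takes place in the orbit space and rests on a count of the gaps in an invariant set of unlinked orbits.
\end{abstract}

\section{Introduction}

Let $\F$ be a Reebless foliation of a closed hyperbolic $3$-manifold $M$, and let $\wF$ be its lift to $\wM=\mathbf H^3$. Each leaf $F$ of $\wF$ is a properly embedded plane \cite{No}. For a suitable metric on $M$ it is isometric to $\mathbf H^2$ \cite{Ca}, so it has a circle at infinity $\pin F$. The foliation has the {\em continuous extension property} if, for every $F$, the inclusion extends to a continuous map
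$$F\cup\pin F\ \longrightarrow\ \wM\cup\Sph .$$
Whether this always holds is Question 10.2 in Calegari's problem list \cite{Cal1}.

The main theorem of Fenley's article \cite{Fe3} gives a positive answer when $\F$ is almost transverse to a quasigeodesic pseudo-Anosov flow with a singular orbit. Here {\em almost transverse} means transverse after some singular orbits, possibly none, are blown up into annuli. A flow is {\em quasigeodesic} if its orbits lift to quasigeodesics of $\wM$. So the theorem makes two demands on one flow, one dynamical and one geometric. We show that either of them suffices.

\stmt{Main theorem} Let $\F$ be a Reebless foliation of a closed hyperbolic $3$-manifold. Suppose that
\begin{itemize}
\item[(i)] $\F$ is almost transverse to a pseudo-Anosov flow, or
\item[(ii)] $\F$ is transverse to a quasigeodesic flow.
\end{itemize}
Then $\F$ has the continuous extension property. In particular every leaf of $\wF$ has locally connected limit set.
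\medskip

In (i) the flow is arbitrary. It may be Anosov, and it may fail to be quasigeodesic. The Reebless condition is automatic in this case \cite[Proposition 4.3]{Fe3}. By geometrization, the atoroidal manifolds considered in \cite{Fe3} are hyperbolic.

The proof of (i) also makes the recent results of Fenley, Landry and Taylor \cite{FLT} available with no geometric hypothesis on a singular flow.

\stmt{Corollary A} Let $\F$ be almost transverse to a pseudo-Anosov flow with a singular orbit, in a closed hyperbolic $3$-manifold. Then there is $k$ so that the map $\pin F\to\Sph$ is at most $k$ to one for every leaf $F$ of $\wF$.
\medskip

A conjecture of Thurston and Calegari predicts that every transversely oriented taut foliation of a closed hyperbolic $3$-manifold is almost transverse to a pseudo-Anosov flow; see \cite{Cal3} and \cite[Conjecture 0.3]{MZ}. Reebless foliations of such manifolds are taut, and passing to a double cover does not affect continuous extension. Hence:

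\stmt{Corollary B} The conjecture of Thurston and Calegari implies that every Reebless foliation of a closed hyperbolic $3$-manifold has the continuous extension property.
\medskip

We do not prove that conjecture, and the question for arbitrary Reebless foliations remains open.

Most of the work goes into the next theorem, in which no transverse foliation appears. An Anosov flow is {\em $\R$-covered} if its lifted stable and unstable foliations have leaf space $\R$.

\stmt{Theorem C} Let $\Phi$ be a pseudo-Anosov flow in a closed hyperbolic $3$-manifold. The following are equivalent:
\begin{itemize}
\item[(1)] $\Phi$ is not an $\R$-covered Anosov flow;
\item[(2)] the number of closed orbits of $\Phi$ in a free homotopy class is uniformly bounded;
\item[(3)] $\Phi$ is quasigeodesic.
\end{itemize}
In particular $\Phi$ is quasigeodesic whenever it has a singular orbit.
\medskip

Fenley proved $(3)\Rightarrow(1)$ in \cite{Fe1} and $(2)\Leftrightarrow(3)$ in \cite{Fe5}. He proved $(1)\Rightarrow(2)$ for Anosov flows in \cite{Fe6}. We prove $(1)\Rightarrow(2)$ for all pseudo-Anosov flows, by an argument which does not use the results of \cite{Fe6}.

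Section 2 reviews earlier work and outlines the proofs, and section 3 collects background. Section 4 contains the counting argument. Sections 5 and 6 study limits of long strings of lozenges and prove theorem C. The main theorem is proved in section 7, and section 8 lists some questions.

\section{Earlier results and outline of the proofs}

The first foliations shown to have the continuous extension property were fibrations over the circle, by Cannon and Thurston \cite{CT}. Fenley and Mosher \cite{FM} showed that the pseudo-Anosov flows almost transverse to finite depth foliations are quasigeodesic, so \cite{Fe3} covers those foliations. In \cite{Fe4} Fenley showed that pseudo-Anosov flows without perfect fits in hyperbolic manifolds are quasigeodesic. He deduced continuous extension for $\R$-covered foliations and for foliations with one sided branching. In \cite{Fe6} he obtained it for the stable and unstable foliations of Anosov flows.

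Fenley, Landry and Taylor \cite{FLT} gave a short proof of the theorem of \cite{Fe3}. They showed that the boundary maps of all the leaves are induced by the sphere filling curve of the flow, constructed in \cite{Fr2,Fe5}. They still assume that the flow is both quasigeodesic and almost pseudo-Anosov.

Here is the outline of the proof of theorem C. Large free homotopy classes lift to long strings of lozenges in the orbit space. Their limits are bi-infinite strings, whose corners form a closed invariant set $\cS$. If the flow is not $\R$-covered then some periodic orbit lies in no lozenge. We use this orbit to find a subfamily $\cB$ of strings which do not cross one another. The general plan of taking limits of long free homotopies, and then passing to a family without crossings, comes from \cite{Fe6}. There it is carried out with immersed surfaces in $M$ and hyperbolic metrics on the stable leaves. We work with the corner orbits alone.

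The set $\cB$ behaves like a geodesic lamination on a compact surface, in that it has only finitely many gaps up to covering translations. Shifting along the strings permutes the gaps. So a power of the shift agrees, on a whole chain of asymptotic strings, with a single covering translation. Since $\pi_1(M)$ contains no $\mathbf Z^2$, each such chain is finite. The periodic orbit above forces one of them to be infinite, which is a contradiction.

The proof of part (ii) of the main theorem is independent and short. A length and area estimate, of the kind used in Carath\'eodory's theorem on conformal maps, gives short crosscuts around every ideal point of a leaf. If the leaf does not extend, it must then cut some ball into infinitely many large pieces. Results of Calegari and Frankel show that arbitrarily many of these pieces contain flow rays with a common endpoint, and there is no room for that.

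Part (i) follows from part (ii) and theorem C, except when the flow is $\R$-covered. In that case we show that the foliation is $\R$-covered too.

\section{Preliminaries: lozenges, clusters and strings}

In sections 3 to 6, $M$ is closed, oriented and hyperbolic, and $\Gamma=\pi_1(M)$. Each nontrivial element of $\Gamma$ lies in a unique maximal cyclic subgroup. This subgroup is the centralizer of the element and is its own normalizer.

Let $\Phi$ be a pseudo-Anosov flow in $M$, as defined in \cite[section 3]{Fe3}. Topological Anosov flows are included. The orbit space $\OO$ of the lifted flow is a plane \cite{FM}, and $\Gamma$ acts on it preserving orientation. Let $\Theta:\wM\to\OO$ be the projection. We use the same letter for a point of $\OO$ and the corresponding flow line.

The stable and unstable leaves through $x\in\OO$ are denoted by $s(x)$ and $u(x)$. They are properly embedded lines or pronged trees, and they cut a neighborhood of $x$ into {\em quadrants}. In every chart stable leaves are vertical, unstable leaves are horizontal, and the orientation is the standard one. This fixes the directions up to a half turn.

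A {\em rectangle} is a product foliated copy of $[0,1]^2$. Two points of a rectangle {\em span} a subrectangle, possibly degenerate, which depends only on the two points. Two points of $\OO$ are {\em linked} if they are the lower left and upper right vertices of a nondegenerate rectangle.

A {\em lozenge} is the interior of a properly embedded, product foliated copy of $[0,1]^2$ with two opposite vertices removed. The two remaining vertices $x,x'$ are its {\em corners} and the four boundary rays are its {\em sides}. The leaves through $x$ are disjoint from the leaves through $x'$. A leaf meets the lozenge exactly when it separates $x$ from $x'$.

A lozenge is {\em positive} if its corners are the lower left and upper right vertices, and {\em negative} otherwise. Reversing the orientation of $M$ exchanges the two signs. A quadrant at $x$ holds at most one lozenge with corner $x$. A positive lozenge consists of all points linked with $x$ by a rectangle in that quadrant.

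A point of $\OO$ is {\em periodic} if its stabilizer is nontrivial. We use the following standard facts; see \cite{Mo}, \cite{BM} and \cite[section 3]{Fe3}.

\begin{itemize}
\item[(P1)] A stable and an unstable leaf meet at most once. Two stable leaves which meet the same two unstable leaves bound a rectangle with them. Since $\Phi$ is not a suspension Anosov flow, there is no {\em product region}. This means a product foliated copy of $[0,\infty)\times[0,1]$ in which each $[0,\infty)\times\{t\}$ is a properly embedded ray in a leaf.

\item[(P2)] A leaf with nontrivial stabilizer contains exactly one periodic point, and any closed invariant set meeting the leaf contains that point. Singular points are periodic. The $\Gamma$-orbit of a periodic point is closed and discrete. Since $M$ is atoroidal the flow is transitive. So periodic points are dense, and so are the translates of any leaf.

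\item[(P3)] There is $\epsilon_0>0$ so that no flow line in $\wM$ lies in the closed $\epsilon_0$-neighborhood of another. Let $w\neq x$ lie in $s(x)$, and let $q$ move along the flow line $x$. Then $d(q,w)$ tends to $0$ in forward time and is bounded away from $0$ in backward time. For $w\in u(x)$ the two directions are exchanged.

\item[(P4)] (Closing lemma) Suppose that $x$ is nonsingular, $g_n\neq 1$ and $g_nx\to x$. Then for large $n$ the elements $g_n$ have fixed points converging to $x$.
\end{itemize}

We also need three theorems of Fenley.

\begin{theorem}[{\cite{Fe2}; see \cite[Theorems 3.5 and 3.6]{Fe3}}]\label{chains}
Two points fixed by the same nontrivial element of $\Gamma$ are joined by a finite chain of lozenges, consecutive ones sharing a corner. Up to translation only finitely many leaves are non separated from another leaf. Two non separated leaves contain periodic points, and these are joined by a chain of at least two lozenges in which consecutive lozenges share a side.
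\end{theorem}

\begin{theorem}[{\cite{Fe5}; see the discussion after Theorem C there}]\label{thick}
There is a uniform bound on the Hausdorff distance in $\wM$ between the two corners of a lozenge with periodic corners.
\end{theorem}

\begin{theorem}[{\cite[Main theorem]{Fe5}}]\label{criterion}
A pseudo-Anosov flow in a closed hyperbolic $3$-manifold is quasigeodesic if and only if its free homotopy classes of closed orbits have uniformly bounded cardinality.
\end{theorem}

A {\em cluster} is the set of all periodic points whose stabilizers lie in a given maximal cyclic subgroup. Freely homotopic closed orbits have lifts in one cluster. A cluster meets each $\Gamma$-orbit in a finite set, because the cyclic subgroup is its own normalizer. If one corner of a lozenge is periodic, then a nontrivial element fixes the lozenge and both corners. So by theorem \ref{chains} a cluster is the vertex set of a connected, locally finite graph whose edges are lozenges.

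A leaf is {\em special} if it is singular or non separated from another leaf. An {\em obstacle} is a periodic point which is singular or is a corner of lozenges of both signs. Lozenges sharing a corner and a side have opposite signs. So by theorem \ref{chains}, every special leaf contains a periodic point whose cluster contains an obstacle. In particular, obstacles exist unless $\Phi$ is an $\R$-covered Anosov flow.

At a nonsingular obstacle there are two lozenges sharing a side, and their far corners lie on a pair of non separated leaves. Hence there are finitely many obstacles up to translation.

A {\em string} is a finite or infinite sequence $(x_i)$ of points on nonsingular leaves, where $x_i,x_{i+1}$ are the corners of a lozenge $L_i$, and $L_{i-1},L_i$ lie in opposite quadrants at $x_i$. All the $L_i$ have the same sign. By induction, for $i<j<k$ the leaves through $x_i$ and the leaves through $x_k$ lie in opposite components of $\OO-(s(x_j)\cup u(x_j))$. Therefore:
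\begin{itemize}
\item[(S)] No rectangle contains two points of a string, and an unstable leaf meets at most two of the leaves $s(x_i)$.
\end{itemize}
A cluster without obstacles is a string.

The next lemma describes how lozenges overlap. Observations such as (a) are well known; see for instance \cite{BFM}.

\begin{lemma}\label{overlap}
Let $L=(0,1)^2$ be a positive lozenge with corners $x=(0,0)$ and $x'=(1,1)$, and let $u_t$ be the unstable leaf at height $t$. Let $L'$ be a lozenge with corners $z,z'$.
\begin{itemize}
\item[(a)] If $z\in L$, then $L'$ is positive. It contains $x'$ if it lies to the upper right of $z$, and it contains $x$ otherwise.
\item[(b)] Suppose that $L'$ is positive, that $z\notin L$, and that the stable side of $L'$ issuing from $z$ contains a point $(c,t)\in L$. Then $L'\cap u_t\subset L\cap u_t$.
\item[(c)] If in (b) we have $z=(c,0)$, then $L'\cap u_t=(c,1)\times\{t\}$, and $z'$ lies on $s(x')$ above $x'$.
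\end{itemize}
The same statements hold after a half turn, and after reflecting in the diagonal and exchanging the two foliations.
\end{lemma}

\begin{proof}
(a) If $L'$ were to the upper left of $z$, then $s(x)$ and $u(x')$ would both cross $L'$. They would then intersect, which they do not. The lower right is excluded in the same way. If $L'$ is to the upper right, then $s(x')$ and $u(x')$ cross $L'$, so $x'\in L'$. The last case is symmetric.

(b) After a half turn assume that $L'$ is to the right of $(c,t)$. Since $L'$ is positive, $z$ is below $(c,t)$. Since $z\notin L$, the point $(c,0)$ is $z$ or lies on the stable side issuing from $z$. So $u(x)$ meets every stable leaf crossing $L'$. It does not meet $s(x')$, so $s(x')$ does not cross $L'$. This gives the inclusion.

(c) The leaf $s(z')$ misses $u(z)=u(x)$, so it does not cross $L$. Hence the right endpoint of $L'\cap u_t$ is $(1,t)$, and $s(z')=s(x')$. The leaf $u(x')$ crosses $L'$, so $z'$ is above it.
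\end{proof}

By (a) and its version for negative lozenges, {\em no lozenge contains an obstacle}.

\section{Unlinked sets and their gaps}

Call $B\subset\OO$ {\em unlinked} if it is $\Gamma$-invariant, it misses the singular leaves, and no two of its points are linked. For any rectangle $R$, the set $B\cap R$ is then linearly ordered from upper left to lower right. The points between two given ones are exactly the points of $B$ in the rectangle which the two span.

We fix a finite family of rectangles. Let $D\subset\wM$ be a compact set whose translates cover $\wM$. Cover $\Theta(D)$ by the interiors of finitely many sets $V$. Each $V$ is either a rectangle, or a neighborhood of a $p$-prong singularity made of $2p$ rectangles, one in each quadrant, with adjacent ones sharing a side. The {\em boxes} of $V$ are $V$ itself in the first case, and the unions of two adjacent rectangles in the second.

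Suppose that two points of $V$ lie on no singular leaf and span a rectangle, possibly degenerate. By (P1) this rectangle meets at most one of the $2p$ prongs of a given singularity. So the two points lie in a common box of $V$.

A {\em gap} of an unlinked set $B$ is a pair of points which are consecutive in $B\cap R$, for some translate $R$ of a box. They are then consecutive in every rectangle containing both. The next proposition is modelled on the finiteness of the complementary regions of a geodesic lamination.

\begin{proposition}\label{gaps}
There is $N$, depending only on $\Phi$ and the boxes, so that every unlinked set has at most $N$ gaps up to translation.
\end{proposition}

\begin{proof}
Choose $\epsilon<\epsilon_0$ so that the closed $\epsilon$-ball about any point of $D$ projects into one of the sets $V$. Identify each box with $[0,1]^2$ and give it the $\ell^1$ metric. By compactness there is $\delta>0$ so that any points $x,z$ at distance less than $\delta$ in a box satisfy:
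\begin{itemize}
\item $d(q,z)<\epsilon$ for some point $q$ of the flow line $x$;
\item $d(q,z)<\epsilon$ for every point $q$ of $x\cap D$.
\end{itemize}

Let $\{x,z\}$ be a gap of length less than $\delta$ in a box. By the first property and (P3), there is $q\in x$ with $d(q,z)=\epsilon$. Choose $g\in\Gamma$ with $gq\in D$. Then $gx$ and $gz$ lie in one set $V$, hence in one box. They are consecutive there, and by the second property their distance is at least $\delta$.

So every gap has a translate of length at least $\delta$ in some box. Both coordinates are monotone along $B\cap R$, so a box $R$ contains at most $2/\delta$ such gaps.
\end{proof}

\begin{corollary}\label{fewperiodic}
An unlinked set contains only finitely many $\Gamma$-orbits of periodic points. In particular it meets each cluster in a finite set.
\end{corollary}

\begin{proof}
Let $B$ be the union of $m$ such orbits. It is unlinked and meets each box in a finite set. Each of the $m$ orbits has a point in some box. That point either belongs to a gap of $B$ or is the only point of $B$ in the box. So $m$ is at most $2N$ plus the number of boxes.
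\end{proof}

\begin{proposition}\label{obstacles}
There is a uniform bound on the size of the clusters which contain an obstacle.
\end{proposition}

\begin{proof}
There are finitely many such clusters up to translation, so it is enough to show that each is finite. Each contains finitely many obstacles. An infinite one therefore contains an infinite injective path $x_0,x_1,\dots$ in which $x_0$ is the only obstacle. Let $L_i$ be the lozenge between $x_i$ and $x_{i+1}$. These lozenges have the same sign, which we may take to be positive. For $i\geq1$ the set of points linked with $x_i$ is $L_{i-1}\cup L_i$.

We claim that no $L_i$ contains a translate of any $x_j$. Otherwise take $gx_j\in L_i$ with $i$ minimal. Then $j\geq 1$, since $gx_0$ is an obstacle. By lemma \ref{overlap}(a), one of $gL_{j-1},gL_j$ contains $x_i$. So $x_i$ is not an obstacle, and $i\geq1$. By lemma \ref{overlap}(a) again, the other corner $gx_{j\pm1}$ of that lozenge lies in $L_{i-1}$. This contradicts minimality.

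Hence the translates of $x_1,x_2,\dots$ form an unlinked set, contrary to corollary \ref{fewperiodic}.
\end{proof}

\section{Limits of long strings of lozenges}

In this section assume that the sizes of the clusters are not bounded. By proposition \ref{obstacles}, every sufficiently large cluster is a string without obstacles. Choose the orientation of $M$ so that there are arbitrarily long positive ones.

Let $P_n$ be the set of points $x_0$ which are the middle term of a positive string $x_{-n},\dots,x_n$ in a cluster without obstacles. Define
$$\cS\ =\ \bigcap_{n\geq1}\overline{P_n}.$$
This set is closed and invariant. It is nonempty, because the nested sets $\overline{P_n}$ all meet the compact set $\Theta(D)$. We say that lozenges {\em converge} if their corners do.

\begin{lemma}\label{limit}
Let $L^n$ be positive lozenges whose corners converge to $x$ and $x'$. Suppose that no leaf through $x$ or $x'$ is special. Then $x,x'$ are the corners of a positive lozenge $L$. The sides of $L^n$ converge to those of $L$, and each point of $L$ lies in $L^n$ for large $n$.
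\end{lemma}

\begin{proof}
Intersections of nonsingular leaves persist under perturbation. So $s(x)\cap u(x')$ and $u(x)\cap s(x')$ are empty. Pass to a subsequence so that the sides of $L^n$ converge to four rays, two at $x$ and two at $x'$. A leaf crossing one of these rays meets $L^n$ for large $n$ and contains neither $x$ nor $x'$. Hence it separates $x$ from $x'$.

Conversely, a leaf separating $x$ from $x'$ meets $L^n$ for large $n$. So every separating stable leaf meets every separating unstable leaf.

Let $u$ be a separating unstable leaf, and suppose that it misses $s(x)$. Choose $u'$ crossing the stable ray at $x'$, so near $x'$ that $u$ separates $u'$ from $x$. Let $s_t$, for $0<t\leq1$, be the stable leaves through an initial segment of the unstable ray at $x$, with $s_t\to s(x)$ as $t\to 0$. Each $s_t$ meets $u$, $u'$ and all unstable leaves between them. None of these unstable leaves meets $s(x)$. Since $s(x)$ is not special, the $s_t$ accumulate only on $s(x)$ as $t\to0$. So all the intersection points escape to infinity. This produces a product region, contrary to (P1).

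Thus $u$ meets $s(x)$, and it does so in the chosen ray because it crosses $L^n$. The same argument applies to the other three rays. So the two stable rays meet the same unstable leaves, and the two unstable rays meet the same stable leaves. The four rays therefore bound a lozenge $L$, and its points lie in $L^n$ for large $n$. The rays are determined by $x$ and $x'$, so no subsequence was needed.
\end{proof}

Let $\cL$ be the set of positive lozenges with a corner in $\cS$.

\begin{proposition}\label{structure}
The set $\cS$ misses all special leaves and all leaves through obstacles. Every $x\in\cS$ belongs to a bi-infinite positive string contained in $\cS$. The two lozenges of $\cL$ at $x$ vary continuously with $x$.
\end{proposition}

\begin{proof}
Let $\cX\subset\OO^{\mathbf Z}$ be the set of termwise limits of strings $x^n_{-m},\dots,x^n_m$ as in the definition of $P_m$, where $m=m(n)\to\infty$. This set is closed and invariant under $\Gamma$ and under the shift. By theorem \ref{thick}, if $x_0^n$ stays in a compact set then so does $x_i^n$ for each fixed $i$. Hence $(x_i)\mapsto x_0$ is a proper map of $\cX$ onto $\cS$.

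Every point of $\OO$ has a neighborhood covered by finitely many rectangles. So by (S), a sequence in $\cX$ takes each value only finitely often.

\medskip\noindent\underline{Claim} $-$ A periodic point $x\in\cS$ has infinite cluster.

\smallskip
Let $g\neq1$ fix $x$. It acts on the compact set of sequences in $\cX$ with $x_0=x$, so one of these sequences is recurrent. That is, there are $m_k\to\infty$ with $g^{m_k}x_i\to x_i$ for every $i$. If $x_i$ is singular then $g^{m_k}$ fixes it for large $k$. Otherwise, by (P4), $x_i$ is a limit of fixed points of powers of $g$. So the closure of the cluster of $x$ contains the infinite set $\{x_i\}$. This proves the claim.
\medskip

By the claim and proposition \ref{obstacles}, $\cS$ misses every cluster containing an obstacle. By (P2) it misses all leaves through such clusters, which gives the first assertion. Lemma \ref{limit} now shows that every element of $\cX$ is a positive string. Continuity follows from properness and lemma \ref{limit}.
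\end{proof}

\begin{lemma}\label{bracket}
If $x,w\in\cS$ are linked, then $s(x)\cap u(w)$ and $u(x)\cap s(w)$ belong to $\cS$.
\end{lemma}

\begin{proof}
By symmetry it is enough to treat $s(x)\cap u(w)$. Points near $x$ and $w$ are also linked, and the intersection point varies continuously. So it is enough to prove that, for large $n$, linked points $x,w\in P_n$ satisfy $s(x)\cap u(w)\in\overline{P_{n-1}}$.

Let $(x_i)$ and $(w_i)$ be their strings, with $x_0=x$ and $w_0=w$. Let $L_i$ be the lozenge between $x_i$ and $x_{i+1}$. By repeated use of lemma \ref{overlap}(a), the strings can be indexed so that $w_i\in L_i$ for $|i|<n$. Let $R_i$ be the rectangle spanned by $x_i$ and $w_i$. Let $I_i$ and $J_i$ be the compact intervals of stable and of unstable leaves meeting $R_i$.

Choose $g\neq1$ fixing $x$ and its four rays and contracting $u(x)$. Choose $h$ in the same way for $w$. Then $g$ fixes every $x_i$. It contracts $u(x_i)$ and expands $s(x_i)$ for even $i$, and does the opposite for odd $i$. The same holds for $h$ and $w_i$.

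Put $f=g^mh^m$ with $m\geq1$. For even $i$, $f$ maps $I_i$ into its interior and $f^{-1}$ maps $J_i$ into its interior. For odd $i$ this holds with $f$ and $f^{-1}$ exchanged. So $f\neq 1$, and $f$ fixes a point $v_i$ in the interior of each $R_i$.

The points $v_i\in L_i$ are distinct and lie in one cluster. For large $n$ this cluster is a string without obstacles. It is positive by lemma \ref{overlap}(a). The leaf $s(v_0)$ separates the $v_i$ with $i<0$ from those with $i>0$, so $v_0\in P_{n-1}$. Finally $s(v_0)\in g^mI_0$ and $u(v_0)\in h^{-m}J_0$. Hence $v_0\to s(x)\cap u(w)$ as $m\to\infty$.
\end{proof}

\begin{lemma}\label{cocompact}
Let $z^n\in L^n\in\cL$. After passing to a subsequence, there are $g_n\in\Gamma$ so that $g_nL^n$ converges to some $L\in\cL$ and $g_nz^n$ converges to a point of $\overline L$.
\end{lemma}

\begin{proof}
Let $x^n$ be a corner of $L^n$. Put $w_1^n=s(x^n)\cap u(z^n)$ and $w_2^n=u(x^n)\cap s(z^n)$. By (P3) there is a point $q_n$ on the flow line $x^n$ with $d(q_n,w_1^n)=d(q_n,w_2^n)$. Translate and pass to a subsequence so that $q_n$ converges. Then $x^n\to x\in\cS$, and we may assume that $L^n\to L\in\cL$.

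Suppose that the common distance tends to $0$ along a subsequence. Then $w_1^n$ and $w_2^n$ tend to $x$, and so does $z^n$.

Otherwise $w_1^n$ and $w_2^n$ both stay outside a small rectangular neighborhood of $x$. Pick $v\in L$ in the interior of this neighborhood. For large $n$ we have $v\in L^n$, and $z^n$ lies in the rectangle spanned by $v$ and the other corner of $L^n$. These rectangles converge to a compact rectangle in $\overline L$.
\end{proof}

\section{Boundedness of free homotopy classes}

We keep the assumption and notation of section 5. Call a lozenge of $\cL$ {\em empty} if it contains no point of $\cS$, and put
$$\cB\ =\ \cS-\bigcup_{L\in\cL}L .$$
This is the set of points of $\cS$ linked with no point of $\cS$. It is closed and unlinked.

By lemma \ref{overlap}(a), if $L\in\cL$ contains a point of $\cS$, then both corners of $L$ lie in lozenges of $\cL$. By the same lemma, if one corner of $L$ lies in a lozenge of $\cL$, then $L$ is not empty. So $L$ is empty if and only if one of its corners is in $\cB$, and then both are. In particular $\cB$ is a union of bi-infinite strings.

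The string of a periodic point lies in one cluster. So by corollary \ref{fewperiodic}, $\cB$ has no periodic points. By (P2), every leaf meeting $\cB$ has trivial stabilizer. We first study $\cB$ and afterwards show that it is nonempty when there is an obstacle.

\begin{lemma}\label{finiteleaf}
Every leaf meets $\cB$ in a finite set. Two consecutive points of this set form a gap of $\cB$.
\end{lemma}

\begin{proof}
Two points on a leaf are asymptotic in one time direction, so some translate of the pair lies in a box. This gives the second assertion. The intersection of $\cB$ with a leaf is closed. It is totally disconnected, since it misses the periodic leaves of the other foliation. If it were infinite, the leaf would contain infinitely many gaps. No two of them would be translates of each other, because the leaf has trivial stabilizer. This contradicts proposition \ref{gaps}.
\end{proof}

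\begin{lemma}\label{accumulate}
Let $s$ be a stable leaf meeting $\cB$, and choose a side of $s$. Then some point of $s\cap\cB$ is a limit of points of $\cB$ lying on that side.
\end{lemma}

\begin{proof}
Draw the chosen side on the right, and let $b$ be the lowest point of $s\cap\cB$. Suppose that $\cB$ does not accumulate on $b$ from the right.

Choose points $q_n$ escaping in the forward direction along $b$, and distinct $g_n\in\Gamma$, so that $g_nq_n$ converges. The points $b_n=g_nb$ are distinct and converge to some $b_\infty\in\cB$. This point is interior to a translate $R$ of a box. After passing to a subsequence, and turning $R$ by a half turn if needed, each $g_n$ preserves the directions right and down. We may also assume that $(b_n)$ is strictly monotone in the order of $\cB\cap R$.

The points later than $b_n$ in this order lie to the right of $s(b_n)$, and they do not accumulate on $b_n$. So for $n\geq 2$ the point $b_n$ has an immediate successor $b_n^+$. It lies between $b_n$ and one of $b_{n-1},b_{n+1}$, so $b_n^+\to b_\infty$.

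The pairs $\{b,g_n^{-1}b_n^+\}$ are gaps. Since $b$ has trivial stabilizer, proposition \ref{gaps} shows that $g_n^{-1}b_n^+$ takes finitely many values. We may assume that it is a constant $z$. Then $z\notin s$, so $w=u(b)\cap s(z)$ is different from $b$. But $g_nw\to b_\infty$, which gives $d(q_n,w)\to0$. This contradicts (P3).
\end{proof}

\begin{lemma}\label{finiteclass}
Every $b\in\cB$ lies in a set $\cC\subset\cB$ with the following properties. It is a finite union of bi-infinite strings, and if a leaf meets $\cC$ then all points of $\cB$ on that leaf belong to $\cC$.
\end{lemma}

\begin{proof}
A {\em flag} is a pair $(x,L)$, where $x\in\cB$ is a corner of $L\in\cL$. Draw $L$ to the upper right of $x$, and let $x'$ be its other corner. We define three operations on flags. Each moves to a new point and takes the upper right lozenge there:
\begin{itemize}
\item $\tau$ moves to $x'$;
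\item $\alpha$ moves to the next point of $\cB$ above $x$ on $s(x)$, if there is one;
\item $\beta$ moves to the next point of $\cB$ to the right of $x$ on $u(x)$, if there is one.
\end{itemize}
Then $\tau$ is a bijection and $\alpha,\beta$ are partially defined injections. All three commute with $\Gamma$.

By lemma \ref{overlap}(c), passing to the upper right corner maps $\cB\cap u(x)$ into $\cB\cap s(x')$. It takes the order from left to right to the upward order. The symmetric form of lemma \ref{overlap}(c) provides an inverse. Hence $\tau\beta=\alpha\tau$ as partial maps, and likewise $\tau\alpha=\beta\tau$. So $\tau^2$ commutes with $\alpha$ and $\beta$.

Fix a flag $f$ at $b$. Let $X$ be the set of flags obtained from $f$ by repeatedly applying $\tau^{\pm1},\alpha^{\pm1},\beta^{\pm1}$, and let $\cC$ be the set of underlying points. It is a union of bi-infinite strings, and it has the second property by lemma \ref{finiteleaf}. If none of $\alpha^{\pm1},\beta^{\pm1}$ is defined at $f$, then the same holds at every $\tau^if$, and $\cC$ is a single string.

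Otherwise one of $\alpha^{\pm1},\beta^{\pm1}$ is defined at each flag of $X$, so each point of $\cC$ belongs to a gap. By proposition \ref{gaps}, $X$ meets finitely many $\Gamma$-orbits of flags. An element of $\Gamma$ which takes one flag of $X$ to another preserves $X$. Hence the stabilizer $G$ of $X$ has finitely many orbits in $X$.

Two of the flags $\tau^{2i}f$ lie in the same $G$-orbit. So $kf=\tau^{2m}f$ for some $m>0$ and some $k\in G$, and $k\neq1$. Both $k$ and $\tau^{2m}$ commute with $\tau,\alpha,\beta$, so they agree on all of $X$. For $g\in G$ it follows that
$$gkf\ =\ g\tau^{2m}f\ =\ \tau^{2m}gf\ =\ kgf .$$
Since $b$ has trivial stabilizer, $gk=kg$. Thus $G$ lies in the centralizer of $k$, and $\langle k\rangle$ has finite index in $G$. So $X$ consists of finitely many $\langle k\rangle$-orbits, and each of them lies over a single string.
\end{proof}

\begin{theorem}\label{bounded}
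If $\Phi$ is not an $\R$-covered Anosov flow, then its clusters have uniformly bounded size.
\end{theorem}

\begin{proof}
Suppose not, so that $\cS,\cL,\cB$ are defined. Let $\sigma$ be an obstacle. By (P2), a given lozenge of $\cL$ meets a translate of $s(\sigma)$ and a translate of $u(\sigma)$. These intersect at a point $y$ of the lozenge. By proposition \ref{structure}, $s(y)$ and $u(y)$ miss $\cS$.

If a lozenge meets $u(y)$, call the intersection its {\em trace}. This is an open interval whose endpoints lie on the stable leaves of the two corners. It varies continuously with the lozenge in $\cL$.

\medskip\noindent\underline{Claim 1} $-$ The set of lozenges of $\cL$ containing $y$ is compact.

\smallskip
Let $y\in L^n\in\cL$. By lemma \ref{cocompact} we may assume that $g_nL^n\to L\in\cL$ and $g_ny\to z\in\overline L$. The orbit of $y$ in $M$ is asymptotic in both directions to the closed orbit of $\sigma$. So if infinitely many $g_n$ are distinct, then $z$ is a translate of $\sigma$. This is impossible, because an obstacle lies neither in $L$ nor on a leaf through a corner of $L$.

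So along a subsequence $g_n$ is a constant $g$, and $L^n\to g^{-1}L$. The closure of this lozenge contains $y$. Since the leaves of $y$ miss $\cS$, the lozenge itself contains $y$. This proves the claim.
\medskip

By claim 1, among the lozenges of $\cL$ containing $y$ there is one, $L$, whose trace is minimal under inclusion. Take coordinates $L=(0,1)^2$ as in lemma \ref{overlap}. Identify the closure of the trace with $[0,1]$, and let $s_c$ be the stable leaf through $c\in[0,1]$. Let $a\in(0,1)$ correspond to $y$. Then $s_a$ misses $\cS$.

\medskip\noindent\underline{Claim 2} $-$ The lozenge $L$ is empty.

\smallskip
Suppose that $(c,t)\in L\cap\cS$. This point is linked with both corners of $L$. By lemma \ref{bracket}, the points $(c,0)$ and $(c,1)$ lie in $\cS$. By lemma \ref{overlap}(c), they are corners of lozenges of $\cL$ with traces $(c,1)$ and $(0,c)$ respectively. Since $c\neq a$, one of these traces contains $a$. This contradicts minimality and proves the claim.
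\medskip

Let $\cT$ be the set of traces of empty lozenges which are properly contained in $(0,1)$. By lemma \ref{overlap}(b), any two members of $\cT$ are nested or disjoint. No member contains $a$, by minimality, and none has $a$ as an endpoint.

By claim 2 the corner $(0,0)$ lies in $\cB$. Let $\cC$ be the set given for this corner by lemma \ref{finiteclass}, and put
$$E\ =\ \{\,c\in[0,a)\ :\ s_c\cap\cC\neq\emptyset\,\}.$$
This set contains $0$, and it is finite by (S). Let $c$ be the largest element of $E$ which lies in no member of $\cT$. It exists because $0$ lies in none.

\medskip\noindent\underline{Claim 3} $-$ Some member of $\cT$ has left endpoint $c$.

\smallskip
By lemma \ref{accumulate} there are $b^n\in\cB$ converging to a point $b\in s_c$ from the side containing $y$. For large $n$ we have $s(b^n)=s_{c_n}$, where $c<c_n<a$ and $c_n\to c$. The points $b$ and $b^n$ are not on $u(y)$. So each is a corner of an empty lozenge whose stable side, issuing from that corner, crosses $u(y)$. Let $I$ and $I^n$ be the traces of these lozenges. Then $I^n\to I$.

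The interval $I^n$ has $c_n$ as an endpoint. By claim 2 and lemma \ref{overlap}(b) it belongs to $\cT$. It therefore contains neither $c$ nor $a$, so $I^n\subset(c,a)$. The limit $I$ is a nondegenerate interval with endpoint $c$ and is contained in $(c,a)$. This proves the claim.
\medskip

Suppose that $(c,d)\in\cT$. The corresponding lozenge has a corner in $\cB\cap s_c\subset\cC$. So its other corner is in $\cC$ too, and $d\in E$. Hence there is a largest interval $(c,d)$ of this form.

By the choice of $c$, the point $d$ lies in some $I'\in\cT$. This interval meets $(c,d)$ and is not contained in it, so it contains $(c,d)$. It does not contain $c$. Hence $I'=(c,d')$ with $d'>d$, which contradicts the choice of $d$.
\end{proof}

\begin{proof}[Proof of theorem C]
Conditions (1) and (3) concern only the universal cover. So in proving $(1)\Rightarrow(3)$ we may assume that $M$ is oriented. Theorem \ref{bounded} then bounds the free homotopy classes, and theorem \ref{criterion} gives (3). The equivalence of (2) and (3) is theorem \ref{criterion}. Finally, $\R$-covered Anosov flows in closed hyperbolic $3$-manifolds are not quasigeodesic \cite{Fe1}.
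\end{proof}

\section{Continuous extension of the leaves}

Let $\F$ be a Reebless foliation of a closed hyperbolic $3$-manifold, and fix a leaf $F$ of $\wF$. Identify $\wM\cup\Sph$ with the closed unit ball, with center $o$, and write $|p-q|$ for Euclidean distance. Lengths and areas in $F$ refer to its hyperbolic metric, which is comparable to the metric induced from $\mathbf H^3$.

Cover $M$ by finitely many foliation charts of diameter less than $1$. Each lifted chart meets $F$ in at most one plaque \cite{No}. The first lemma needs no flow.

\begin{lemma}\label{wedges}
For every $\xi\in\pin F$ there are wedges $W_n\subset F$, each bounded by two geodesic rays from a common point, with the following properties. Their closures form a neighborhood basis of $\xi$ in $F\cup\pin F$, and the Euclidean length of $\partial W_n$ tends to $0$.
\end{lemma}

\begin{proof}
Put $h(z)=e^{-d(o,z)}$. The Euclidean length of a path in $F$ is at most a constant times the integral of $h$ along it. Counting lifted charts in a ball gives $K$ so that the area of $\{z\in F: h(z)>\lambda\}$ is at most $K\lambda^{-2}$. So for every measurable $A\subset F$,
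$$\int_A h\ \leq\ \int_0^\infty\min\{\operatorname{area}(A),\,K\lambda^{-2}\}\,d\lambda\ =\ 2\sqrt{K\operatorname{area}(A)} .$$

Take polar coordinates $(t,\theta)$ in $F$ about a point $y$, and let
$$\ell(y)=\int_0^{2\pi}\!\!\int_0^\infty h\ dt\,d\theta .$$
The area element is $\sinh t\,dt\,d\theta$. By the inequality above, for $k\geq 1$ the annulus $k\leq t\leq k+1$ contributes $O(e^{-k/2})$ to $\ell(y)$, uniformly in $y$. Since $F$ is properly embedded, a disk of fixed radius about $y$ contributes an amount tending to $0$ as $y$ leaves compact sets. Hence $\ell(y)\to0$.

Let $y_n\to\xi$ along a geodesic ray. On each side of this ray, consider the rays from $y_n$ making an angle between $\pi/4$ and $\pi/2$ with the direction of $\xi$. Along one of them the integral of $h$ is at most $4\ell(y_n)/\pi$. These two rays bound the required wedge.
\end{proof}

For a quasigeodesic flow let $\OO$ again denote the orbit space, and let $e^\pm:\OO\to\Sph$ give the two endpoints of a flow line. We use the following results of Calegari and Frankel.

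\begin{theorem}[\cite{Cal2,Fr1,Fr2}]\label{qgfacts}
For a quasigeodesic flow in a closed hyperbolic $3$-manifold, the flow lines are uniform quasigeodesics, $\OO$ is a plane, and $e^\pm$ are continuous. Every component of a point preimage of $e^+$ or $e^-$ is noncompact. The plane $\OO$ is the interior of a closed disk $\overline\OO$ to which $e^\pm$ extend continuously.
\end{theorem}

\begin{proposition}\label{qgcase}
If $\F$ is transverse to a quasigeodesic flow, then it has the continuous extension property.
\end{proposition}

\begin{proof}
It is enough to show that the inclusion of $F$ has a limit at each $\xi\in\pin F$, since the extension by these limits is then continuous. Take wedges $W_n$ as in lemma \ref{wedges}, and pass to a subsequence so that $\partial W_n$ converges to a point $p_0\in\Sph$. If $p_0$ is not the limit at $\xi$, we may assume that there are $z_n\in W_n$ converging to $p_1\in\Sph$, with $p_1\neq p_0$. Choose $r>0$ with $10r<|p_1-p_0|$, and put
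$$U=\{z\in\wM:\ |z-p_1|<10r\}.$$

Let $C_n$ be the component of $F\cap U$ containing $z_n$. For large $n$ it misses $\partial W_n$, so it lies in $W_n$. The wedges leave every compact set, so we may assume that the $C_n$ are distinct. Follow an arc in $W_n$ from $z_n$ towards $\partial W_n$ until its Euclidean distance from $p_1$ first equals $5r$. This gives an arc $\gamma_n\subset C_n$.

Let $A_n^+$ and $A_n^-$ be the components of $U-F$ adjacent to $C_n$ on its positive and negative sides. Since $U$ is simply connected, no loop in $U$ crosses $C_n$ exactly once. So the pair $(A_n^+,A_n^-)$ determines $C_n$. After passing to a subsequence, and reversing the flow if necessary, the $A_n^+$ are distinct.

The leaf $F$ cuts each lifted chart into at most two pieces. So a compact subset of $U$ meets finitely many components of $U-F$. For the same reason, a hyperbolic ball of radius $\rho$ whose $1$-neighborhood lies in $U$ meets at most $N(\rho)$ of them, where $N(\rho)$ does not depend on the ball.

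\medskip\noindent\underline{Claim} $-$ For large $n$, the forward flow ray from any $w\in\gamma_n$ stays within Euclidean distance $r$ of $w$. Apart from $w$, it lies in $A_n^+$.

\smallskip
A flow line meets $F$ at most once, because $F$ separates $\wM$. So the ray stays in $A_n^+$ as long as it stays in $U$. Suppose that it reaches Euclidean distance $r$ from $w$, and stop it at the first such time. This segment is a uniform quasigeodesic whose endpoints are at Euclidean distance $r$. It therefore meets a compact subset of $\wM$ independent of $n$ and $w$. It also stays within $6r$ of $p_1$, so it meets a fixed compact subset of $U$. This can happen for only finitely many $n$, which proves the claim.
\medskip

The arcs $\Theta(\gamma_n)$ are pairwise disjoint. Pass to a subsequence so that their initial and final points converge to $v_0$ and $v_1$ in $\overline\OO$. Put $\varphi=|e^+-p_1|$, a continuous function on $\overline\OO$. By the claim, $\varphi(v_0)\leq r$ and $\varphi(v_1)\geq4r$.

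Fix $m$. We can choose $2m+1$ of the arcs and compact disks $V_0,V_1\subset\OO$ containing their initial and final points, with $\varphi<2r$ on $V_0$ and $\varphi>3r$ on $V_1$. Shorten the arcs so that they join $V_0$ to $V_1$ and meet these disks only at their endpoints. Number them $\eta_{-m},\dots,\eta_m$ in cyclic order, starting from the unbounded complementary region. Then for $1\leq j\leq m$, the set
$$V_0\cup V_1\cup\eta_{-j}\cup\eta_j$$
separates the interior of $\eta_0$ from infinity.

Pick $v\in\eta_0$ with $\varphi(v)=5r/2$, and let $p=e^+(v)$. The component of $(e^+)^{-1}(p)$ containing $v$ is closed, noncompact and disjoint from $V_0\cup V_1$. So it meets $\eta_j$ or $\eta_{-j}$ for every $j$. By the claim, at least $m$ of the sets $A_n^+$ contain flow rays converging to $p$.

These rays are uniform quasigeodesics with a common endpoint. So there is $\rho$, depending only on the flow, such that they all meet a ball of radius $\rho$ which can be taken arbitrarily near $p$. Hence $m\leq N(\rho)$. Since $m$ was arbitrary, this is a contradiction.
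\end{proof}

It remains to treat the pseudo-Anosov flows which are not quasigeodesic.

\begin{proposition}\label{skew}
A foliation $\F$ transverse to an $\R$-covered Anosov flow in a closed hyperbolic $3$-manifold is $\R$-covered.
\end{proposition}

\begin{proof}
The flow is not a suspension. By \cite{Ba,Fe1}, $\OO$ can be identified with the strip $\{(a,b):|a-b|<1\}$, with vertical stable leaves and horizontal unstable leaves. Each point $x=(a,b)$ is a corner of a lozenge whose other corner is $x'=(b+1,a+1)$.

Let $F$ be a leaf of $\wF$. We claim that the open set $\Theta(F)$ never contains both $x$ and $x'$. By (P2) it is enough to check this for periodic $x$. Some $g\in\Gamma$ then translates the flow line $x$ forward and the flow line $x'$ backward. If $F$ met both, $gF$ would lie on both sides of $F$. This proves the claim.

Taking $b$ close to $a-1$, we see that $\Theta(F)$ does not contain the union of an open interval of stable leaves. The same holds for unstable leaves.

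By \cite[Proposition 4.1]{Fe3}, the boundary components of $\Theta(F)$ are leaves. Every leaf separates the two ends of the strip, so there are at most two boundary components. By the previous paragraph, $\Theta(F)$ must be one of the triangles
$$\{a>c,\ b<c+1\}\qquad\text{or}\qquad\{b>c,\ a<c+1\}$$
in the strip. Such a triangle projects to an open interval of length $2$ in each coordinate axis, and the two intervals determine it.

Suppose that leaves $F_n$ converge to two distinct leaves $F$ and $F'$. Then $\Theta(F)$ and $\Theta(F')$ are disjoint, since a flow line meeting both would meet $F_n$ twice. So their projections to one of the axes are different. Their union therefore contains two points whose coordinates on that axis differ by more than $2$. Both points lie in $\Theta(F_n)$ for large $n$, which is impossible. Hence the leaf space of $\wF$ is Hausdorff, and $\F$ is $\R$-covered.
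\end{proof}

\begin{proof}[Proof of the main theorem]
Part (ii) is proposition \ref{qgcase}. For part (i), let $\F$ be almost transverse to the pseudo-Anosov flow $\Phi$.

\medskip\noindent\underline{Case 1} $-$ $\Phi$ is not an $\R$-covered Anosov flow.

\smallskip
By theorem C, $\Phi$ is quasigeodesic. So is the blow up of $\Phi$ which is transverse to $\F$ \cite{FM}. Now apply proposition \ref{qgcase}, or alternatively \cite[Theorem 1.1]{FLT}.

\medskip\noindent\underline{Case 2} $-$ $\Phi$ is an $\R$-covered Anosov flow.

\smallskip
There is no singular orbit to blow up, so $\Phi$ is transverse to $\F$. By proposition \ref{skew}, $\F$ is $\R$-covered. Every $\R$-covered foliation of a closed hyperbolic $3$-manifold has the continuous extension property \cite{Fe4}.
\medskip

In all cases the limit set of a leaf is a continuous image of a circle, so it is locally connected.
\end{proof}

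\begin{proof}[Proof of corollary A]
By \cite[Corollary 1.2]{FLT}, the conclusion holds for every foliation transverse to a quasigeodesic blow up of a pseudo-Anosov flow. As in case 1, theorem C supplies the quasigeodesic hypothesis.
\end{proof}

\section{Foliations without a transverse flow}

Lemma \ref{wedges} and the first two paragraphs of the proof of proposition \ref{qgcase} apply to any Reebless foliation. They show that a leaf which fails to extend meets some Euclidean ball in infinitely many components of definite diameter. The flow is used only to rule this out, and we have not been able to do so without it.

\stmt{Question 1} Let $F$ be a lifted leaf of an arbitrary Reebless foliation, and let $U$ be a Euclidean ball centered on $\Sph$. Given $\delta>0$, do only finitely many components of $F\cap U$ meet the concentric ball of half the radius and have diameter at least $\delta$?

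\smallskip
A positive answer would give the continuous extension property for all Reebless foliations.

\stmt{Question 2} Is every transversely oriented taut foliation of a closed hyperbolic $3$-manifold transverse to a quasigeodesic flow?

\smallskip
By part (ii) of the main theorem this would also be enough.

\stmt{Question 3} Can the bound in theorem C be estimated from a Markov partition of the flow?

\smallskip
The count in proposition \ref{gaps} is explicit, but theorem \ref{bounded} is proved by taking limits.

\end{document}
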